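\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lob}{\mathcal{L}}
\newcommand{\dL}{d_{\Lob}}
\newcommand{\cL}{c_{\Lob}}
\newcommand{\eu}{\mathfrak{e}}
\newcommand{\step}[2]{\medskip\noindent\emph{\textbf{Step #1:} #2}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ach}{arcosh}

\title{Least distortion embeddings in Lobachevsky space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
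The least distortion of a graph in Lobachevsky space, with the dimension and the curvature left free, is determined up to a universal constant. It is the distortion needed to embed the graph in Hilbert space below the scale set by its Gromov hyperbolicity constant. No bound on the degrees is assumed. Semidefinite programming therefore finds, in polynomial time, a hyperbolic embedding of any finite graph whose distortion is within a constant factor of the optimum. An infinite graph has a bi-Lipschitz embedding in infinite-dimensional Lobachevsky space exactly when it is Gromov hyperbolic and embeds coarsely in Hilbert space. For arbitrary $n$-point metrics, hyperbolic embeddings improve on Euclidean ones by a factor $O(\sqrt{\log\log n})$ at most, which is sharp, and the least hyperbolic distortion is NP-hard to approximate within $c(\log\log n)^{1/4}$.
\end{abstract}

\maketitle
\tableofcontents

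\section{Introduction}

The distortion of an embedding measures how far it is from multiplying all distances by one constant, and an embedding problem asks how small the distortion can be made in a given target. For Hilbert space the answer is classical. Schoenberg characterized isometric embeddability by positive semidefiniteness \cite{Schoenberg}, Bourgain showed that distortion $O(\log n)$ suffices for $n$ points \cite{Bourgain85}, and Linial, London, and Rabinovich expressed the least distortion as a semidefinite program \cite{LLR}. For Lobachevsky space the isometric question was settled by Krein \cite{Krein}: the kernel $\cosh d$ must have one positive square. Putinar and Vishwakarma recently developed the completion theory of such kernels and studied the distortion of their canonical completions on trees and chordal graphs \cite{PV}. This article determines, up to a constant factor, the least distortion among \emph{all} embeddings of an \emph{arbitrary} graph.

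\subsection{Hyperbolic embeddings and their antecedents}

Trees embed almost isometrically in the hyperbolic plane after rescaling \cite{Sarkar}, which has made hyperbolic space a common target for hierarchical data and networks \cite{Sala}. Beyond trees, the known guarantees assume bounded geometry. Bonk and Schramm proved that a Gromov hyperbolic geodesic space of bounded growth is roughly similar to a subset of a finite-dimensional Lobachevsky space \cite{BS}. Verbeek and Suri bounded the distortion of a graph in terms of its quasi-cyclicity and its degree \cite{VS}. Naor, Peres, Schramm, and Sheffield embedded a Lobachevsky space of fixed dimension in a finite product of trees \cite{NPSS}. With Matou\v sek's theorem on trees \cite{Matousek}, this gives its $n$-point subsets Euclidean distortion $O(\sqrt{\log\log n})$, with a constant that depends on the dimension.

On the algorithmic side, Tabaghi and Dokmani\'c proposed a semidefinite relaxation for hyperbolic distance data \cite{TD}. We know of no earlier approximation guarantee for the least hyperbolic distortion beyond the factor $O(\log n)$ that follows from Bourgain's theorem. The closest results concern tree targets. For these there are constant-factor algorithms for unweighted graphs, based on layering by the distance to a root \cite{BIS,Chepoi}, and hardness within a small constant \cite{ABFPT}.

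\subsection{Anchoring at infinity}

The anchoring of \cite{PV} turns a Lorentz-Gram matrix $(k_{ij})$ into the positive semidefinite matrix $(k_{io}k_{jo}-k_{ij})$. This condition is quadratic in the anchor row, so it gives a semidefinite program only when that row is known. We place the anchor at infinity, which amounts to using the half-space model
\[
\Lob:=\{(p,h):p\in\ell_2,\ h>0\},\qquad ds^2=\frac{|dp|^2+dh^2}{h^2}.
\]
The distance between $u=(p,h)$ and $u'=(p',h')$ satisfies
\begin{equation}\label{eq:dist}
4\sinh^2\frac{\dL(u,u')}{2}=\frac{|p-p'|^2+(h-h')^2}{hh'}.
\end{equation}
The reciprocal of the \emph{height} $h$ is the Lorentz product of $u$ with a fixed null vector, and $\log h$ is $1$-Lipschitz. Once the heights are fixed, bounds on hyperbolic distances are linear conditions on the Gram matrix of the vectors $p$. The difficulty thus lies in the choice of heights. We show that for graphs one explicit choice always works, and that for general metrics no efficient rule works unless $\mathrm P=\mathrm{NP}$.

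\section{Main results}

The results come in three stages.
\begin{enumerate}
\item We give a formula for the least distortion of a graph, and an algorithm that attains it.
\item We measure the advantage of Lobachevsky space over Hilbert space.
\item We show that general metrics admit no constant-factor approximation unless $\mathrm P=\mathrm{NP}$.
\end{enumerate}
The letters $c,C$ denote positive absolute constants. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ when also $b\lesssim a$. Graphs are connected and have unit edge lengths. They have at least two and at most countably many vertices, and carry the shortest-path metric $d$.

\begin{defn}[Least distortion]
A map $f:X\to Y$ of metric spaces has distortion at most $D$ if, for some $\lambda>0$,
\[
\lambda\, d_X(x,y)/D\le d_Y(f(x),f(y))\le\lambda\, d_X(x,y)\qquad(x,y\in X).
\]
We write $\cL(X)$, $c_2(X)$, and $c_T(X)$ for the infimal distortion of $X$ in $\Lob$, in $\ell_2$, and in weighted trees, respectively.
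\end{defn}

The freedom in $\lambda$ is the freedom to choose the curvature. For finite $X$ we have
\begin{equation}\label{eq:trivial}
\cL(X)\le\min\{c_2(X),c_T(X)\}.
\end{equation}
Indeed, a Euclidean configuration can be shrunk inside the horosphere $h=1$. A tree metric $\tau$ has realizations with $s\tau\le\dL\le s\tau+\log2$ for every $s>0$, by the product-distance completion of \cite{PV}.

\subsection{A formula for graphs}

\begin{defn}[Hyperbolicity and local Euclidean distortion]
Put $(x|y)_w:=\frac12(d(w,x)+d(w,y)-d(x,y))$. For a graph $G=(V,E)$, let $\delta=\delta(G)\in[1,\infty]$ be the least number $\delta\ge1$ such that
\[
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\qquad(w,x,y,z\in V).
\]
The graph is Gromov hyperbolic if $\delta<\infty$. In that case let $\eu(G)\in[1,\infty]$ be the infimum of all $D\ge1$ for which some $1$-Lipschitz map $\varphi:V\to\ell_2$ satisfies
\begin{equation}\label{eq:local}
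|\varphi(x)-\varphi(y)|\ge\min\{d(x,y)/D,\ 50\delta\}\qquad(x,y\in V).
\end{equation}
\end{defn}

Condition \eqref{eq:local} asks for a Euclidean embedding that may stop separating points once their images are $50\delta$ apart. For a finite graph, $\eu(G)$ is computed by semidefinite programming.

\begin{utheorem}[Distortion formula]\label{T:formula}
Let $G$ be a graph. If $\delta(G)=\infty$, then $\cL(G)=\infty$. Otherwise
\[
\cL(G)\asymp\eu(G).
\]
Moreover, let $D>\eu(G)$, let $\Delta:=\lceil50\delta D\rceil$, and let $o$ be any vertex. There is an embedding $g:V\to\Lob$ in which each vertex $x$ has height $e^{-d(o,x)/\Delta}$ and, for all $x,y\in V$,
\begin{equation}\label{eq:main}
\frac{d(x,y)}{\Delta}\lesssim\dL(g(x),g(y))\lesssim\frac{d(x,y)}{\delta},
\qquad
\Big|\dL(g(x),g(y))-\frac{d(x,y)}{\Delta}\Big|\lesssim1.
\end{equation}
\end{utheorem}

One embedding thus has nearly optimal multiplicative distortion and bounded additive error at the same time. The first consequence is an infinite-dimensional form of the Bonk--Schramm theorem, in which bounded growth gives way to a necessary and sufficient condition. Recall that $G$ embeds coarsely in $\ell_2$ if there is a Lipschitz map $\varphi_0:V\to\ell_2$ with $|\varphi_0(x)-\varphi_0(y)|\to\infty$ uniformly as $d(x,y)\to\infty$.

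\begin{corollary}[Infinite graphs]\label{C:infinite}
A graph has a bi-Lipschitz embedding in $\Lob$ if and only if it is Gromov hyperbolic and embeds coarsely in $\ell_2$.
\end{corollary}

The second consequence is the hyperbolic counterpart of the algorithm of \cite{LLR}.

\begin{utheorem}[Constant-factor approximation]\label{T:algorithm}
A polynomial-time algorithm takes a finite graph $G$ and returns an embedding of $G$ in $\Lob$ with distortion at most $C\cL(G)$.
\end{utheorem}

By the dimension reduction of Benjamini and Makarychev \cite{BM}, the embedding of an $n$-vertex graph can then be placed in dimension $O(\log n)$ at the cost of another constant factor.

\subsection{Comparison with Hilbert space}

\begin{utheorem}[The gain from negative curvature]\label{T:comparison}
Let $n\ge16$.
\begin{enumerate}
\item Every $n$-point metric space satisfies $\cL(X)\le c_2(X)\lesssim\sqrt{\log\log n}\;\cL(X)$.
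\item Every $n$-vertex graph satisfies $c_2(G)\lesssim\cL(G)+\sqrt{\log\log n}$.
\end{enumerate}
\end{utheorem}

The factor $\sqrt{\log\log n}$ is needed in both parts, since the complete binary tree has $\cL=1$ and $c_2\asymp\sqrt{\log\log n}$ \cite{Bourgain86}. By (2), a graph of Euclidean distortion at least $C\sqrt{\log\log n}$ gains only a constant factor in Lobachevsky space, whatever the dimension and the curvature.

\subsection{General metrics}

By Theorem~\ref{T:comparison}(1), the Euclidean semidefinite program approximates $\cL(X)$ within $O(\sqrt{\log\log n})$. Some power of $\log\log n$ is unavoidable.

\begin{utheorem}[Hardness of approximation]\label{T:hardness}
For $n$-point rational metric spaces, it is NP-hard to approximate $\cL(X)$ within a factor $c(\log\log n)^{1/4}$.
\end{utheorem}

The approximability of $\cL$ is therefore $(\log\log n)^{\Theta(1)}$, and Theorem~\ref{T:algorithm} does not extend to weighted graphs unless $\mathrm P=\mathrm{NP}$. We do not close the gap between the exponents $1/4$ and $1/2$.

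\section{Preliminaries}

We identify all separable Hilbert spaces, including countable direct sums, with subspaces of $\ell_2$. Let $\psi$ be Schoenberg's Gaussian map from $\ell_2$ to its unit sphere, so that $\langle\psi(p),\psi(q)\rangle=e^{-|p-q|^2}$ \cite{Schoenberg}. For $a,a'\ge0$,
\begin{gather}
\min\{|p-q|,1\}\le|\psi(p)-\psi(q)|\le\sqrt2\min\{|p-q|,1\},\label{eq:gauss}\\
|a\psi(p)-a'\psi(q)|^2=(a-a')^2+aa'|\psi(p)-\psi(q)|^2.\label{eq:cone}
\end{gather}
The next lemma is known \cite{FH,MP}, and we recall its proof.

\begin{lemma}\label{L:kernels}
\begin{enumerate}
\item There is $F_*:\Lob\to\ell_2$ with $|F_*(u)-F_*(v)|\asymp\min\{\dL(u,v),1\}$.
\item For $0<\theta\le1$ there is a map $\Lob\to\Lob$ that changes each distance $s$ into $\ach(\cosh^\theta s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the hyperboloid model write $u=x_u(1,y_u)$ with $x_u>0$ and $|y_u|<1$. Then $\cosh\dL(u,v)=x_ux_v(1-\langle y_u,y_v\rangle)$. The geometric series shows that $1/\cosh\dL$ is positive semidefinite. Its Gram vectors have squared distances $2-2/\cosh\dL$, which gives (1). All nonconstant Taylor coefficients of $(1-z)^\theta$ are nonpositive. Hence $\cosh^\theta\dL$ has one positive square, and Krein's theorem \cite{Krein,PV} gives (2).
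\end{proof}

We use six further published results. The space $\Lob$ is Gromov hyperbolic with an absolute constant, so the constants in (G) and (GS) are absolute.

\begin{itemize}
\item[(K)] A $1$-Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to a $1$-Lipschitz map on the whole space (Kirszbraun \cite{Kirszbraun}).
\item[(M)] Let $(Y,\varrho)$ be any metric space. A map from a subset of $Y$ to $\ell_2$ with $|f(x)-f(y)|\le H\varrho(x,y)^{1/2}$ extends to $Y$ with the same $H$ (Minty \cite{Minty}).
\item[(F)] Let $q\ge0$ be symmetric and vanish exactly on the diagonal. If $q(x,z)\le2\max\{q(x,y),q(y,z)\}$, then there is a metric $\varrho$ with $q/4\le\varrho\le q$ (Frink \cite{Frink}).
\item[(G)] Every $n$-point subset of $\Lob$ carries a tree pseudometric $\tau$ with $\dL-C_0\log n\le\tau\le\dL$ (Gromov \cite[Section~6.1]{Gromov}).
\item[(GS)] Let $D\ge1$, and let $\gamma:[a,b]\to\Lob$ satisfy $|s-s'|/D-4\le\dL(\gamma(s),\gamma(s'))\le|s-s'|$. Its image is within Hausdorff distance $CD^2$ of the geodesic with the same endpoints (Gou\"ezel and Shchur \cite[Theorem~1.1]{GS}).
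\item[(T)] Every $n$-point tree metric has $c_2\lesssim\sqrt{\log\log n}$ \cite{Matousek}, and the complete binary tree on $n$ vertices has $c_2\gtrsim\sqrt{\log\log n}$ \cite{Bourgain86}.
\end{itemize}

\section{Separation at a single scale}

We first construct Hilbert space maps that separate points at one prescribed scale. These are threshold embeddings in the sense of \cite{DLP}. The additional parameter $A$ allows a separation much larger than the scale $S$, and this will be needed for Theorem~\ref{T:formula}.

\begin{lemma}[Separation]\label{L:scale}
Let $(Y,d_Y)$ be a geodesic space, let $f:Y\to\Lob$ be $1$-Lipschitz, and let $1\le S\le A\le e^S$. There is a $1$-Lipschitz map $F:Y\to\ell_2$ with the following property. If $|F(x)-F(y)|<\frac15\sqrt{AS}$, then there are $x',y'\in Y$ with
\[
d_Y(x,x')\le A,\qquad d_Y(y,y')\le A,\qquad\dL(f(x'),f(y'))\le7S.
\]
\end{lemma}

\begin{proof}
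Write $f=(p,e^t)$, so that $t$ is $1$-Lipschitz on $Y$. For $k\in\mathbb Z$ put
\[
U_k:=\{t\ge kS\},\qquad a_k(x):=\min\{A,d_Y(x,U_k)\},\qquad
\Phi_k(x):=a_k(x)\,\psi\big(e^{-(k+1)S}p(x)\big),
\]
where $a_k=A$ if $U_k$ is empty. Fix $x_0\in Y$ and let $\Phi(x):=\bigoplus_k(\Phi_k(x)-\Phi_k(x_0))$.

\step1{The Lipschitz bound.}
Consider a finite partial sum near a point $x$. If $kS<t(x)$, then $a_k$ vanishes near $x$. If $kS>t(x)+A$, then $a_k=A$ near $x$. Thus at most $A/S+1\le2A/S$ of the $1$-Lipschitz functions $a_k$ vary near $x$. By \eqref{eq:dist}, the pointwise Lipschitz constant of $p$ at $x$ is at most $e^{t(x)}$. By \eqref{eq:gauss}, \eqref{eq:cone}, and $A\le e^S$, the squared pointwise Lipschitz constant of the partial sum is at most
\[
\frac{2A}{S}+2\sum_{kS\ge t(x)}e^{2(t(x)-kS)}\le\frac{5A}S.
\]
As $Y$ is geodesic, every partial sum is $\sqrt{5A/S}$-Lipschitz. So $\Phi$ is well defined, and $F:=\sqrt{S/(5A)}\,\Phi$ is $1$-Lipschitz.

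\step2{The separation property.}
Suppose that $|F(x)-F(y)|<\frac15\sqrt{AS}$, so that $|\Phi(x)-\Phi(y)|<A/2$. Let $k$ be the least integer with $\max\{a_k(x),a_k(y)\}=A$. By \eqref{eq:cone}, both $a_k(x)$ and $a_k(y)$ exceed $A/2$, so $t(x),t(y)<kS$. By \eqref{eq:gauss} and \eqref{eq:cone} again, $|p(x)-p(y)|<e^{(k+1)S}$.

Since $a_{k-1}(x)<A$, a path of length less than $A$ leads from $x$ to $U_{k-1}$. Stop it at its first point $x'$ in $U_{k-1}$, which may be $x$ itself. Along the stopped path $t\le kS$, so $|p(x)-p(x')|\le Ae^{kS}\le e^{(k+1)S}$. Define $y'$ in the same way. Then $|p(x')-p(y')|\le3e^{(k+1)S}$, and both heights lie in $[e^{(k-1)S},e^{kS}]$. By \eqref{eq:dist}, the distance $s:=\dL(f(x'),f(y'))$ satisfies $2\sinh(s/2)\le4e^{2S}$. Hence $s\le4S+3\le7S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:comparison}(1)]
In view of \eqref{eq:trivial}, it suffices to show that an $n$-point set $X\subset\Lob$ has $c_2(X)\lesssim\sqrt{\log\log n}$. Put $J:=\lceil\log_2\log n\rceil$. For $0\le j\le J$, apply Lemma~\ref{L:scale} to the identity of $\Lob$ with $A=S=2^j$. This gives $1$-Lipschitz maps $F_j$ such that
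\begin{equation}\label{eq:threshold}
\dL(u,v)>9\cdot2^j\quad\Longrightarrow\quad|F_j(u)-F_j(v)|\ge2^j/5.
\end{equation}
Let $\tau$ be given by (G). By (T), there is $F_\infty:X\to\ell_2$ with $\tau(u,v)\le|F_\infty(u)-F_\infty(v)|\lesssim\sqrt{\log\log n}\,\tau(u,v)$.

The direct sum $F_*\oplus F_0\oplus\dots\oplus F_J\oplus F_\infty$ has Lipschitz constant $O(\sqrt{\log\log n})$. Consider a pair at distance $s$. If $s\le18$, then $F_*$ separates it by at least $cs$. If $s\ge2C_0\log n$, then $F_\infty$ separates it by at least $s/2$. Otherwise the largest $j\le J$ with $9\cdot2^j<s$ satisfies $2^j\gtrsim s$, and \eqref{eq:threshold} applies.
\end{proof}

\section{The distortion formula}

\subsection{From Lobachevsky space to Hilbert space}

Adding one map for each scale, as above, would lose a factor that grows with the number of scales. For graphs, the parameter $A$ of Lemma~\ref{L:scale} removes this loss.

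\begin{proposition}[Necessity]\label{P:necessity}
Suppose that a graph $G$ embeds in $\Lob$ with distortion at most $D$. Then $\delta=\delta(G)<\infty$, and there is a $1$-Lipschitz map $\varphi:V\to\ell_2$ with
\[
|\varphi(x)-\varphi(y)|\ge\min\{d(x,y)/(CD),\ 50D\delta\}\qquad(x,y\in V).
\]
In particular, $\eu(G)\lesssim\cL(G)$.
\end{proposition}

\begin{proof}
Let $f:V\to\Lob$ satisfy $\lambda d(x,y)/D\le\dL(f(x),f(y))\le\lambda d(x,y)$.

\step1{Shortening the edges.}
If $\lambda>2$, compose $f$ with the map of Lemma~\ref{L:kernels}(2) for $\theta=1/\lambda$. Each edge then has length at most $\ach e<2$. Since $\cosh^\theta s\ge\cosh\theta s$, every distance is at least $d(x,y)/D$. After doubling $D$, we may therefore assume that $\lambda\le2$.

Let $Y$ be the geodesic space obtained by making each edge an interval of length $\lambda$. Extend $f$ to $Y$ along geodesic segments. Then $f$ is $1$-Lipschitz. Each point of $Y$ is within $1$ of a vertex, so
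\begin{equation}\label{eq:qi}
d_Y(x,y)\le D\big(\dL(f(x),f(y))+4\big)\qquad(x,y\in Y).
\end{equation}

\step2{The hyperbolicity constant.}
By (GS), the image of each side of a geodesic triangle in $Y$ is within Hausdorff distance $O(D^2)$ of the corresponding side of a triangle in $\Lob$. Triangles in $\Lob$ are $O(1)$-slim, so \eqref{eq:qi} shows that triangles in $Y$ are $O(D^3)$-slim. Slimness bounds the four-point constant up to an absolute factor \cite[Chapter~III.H.1]{BH}. Thus
\begin{equation}\label{eq:delta}
\lambda\delta\lesssim D^3.
\end{equation}

\step3{Summing the scales.}
For $j\ge0$ apply Lemma~\ref{L:scale} with $S_j:=2^j$ and $A_j:=\min\{e^{S_j},DS_j\}$, and call the resulting map $F_j$. If $|F_j(x)-F_j(y)|<\frac15\sqrt{A_jS_j}$, then \eqref{eq:qi} gives
\[
d_Y(x,y)\le2A_j+D(7S_j+4)\le13DS_j.
\]
Put $\omega_j:=\sqrt{S_j/A_j}$. Then $\omega_jF_j$ separates every pair with $d_Y>13DS_j$ by at least $S_j/5$. Let $M\ge1$ be a constant, let $J:=\lceil MD\rceil$, and set
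\[
\varphi_1:=(F_*\circ f)\oplus\bigoplus_{j=0}^J\omega_jF_j.
\]
Since
\[
\sum_{j=0}^J\omega_j^2\le\sum_{j\ge0}2^je^{-2^j}+\frac{J+1}D\lesssim M,
\]
the Lipschitz constant of $\varphi_1$ is $O(\sqrt M)$. For vertices $x,y$ we have
\[
|\varphi_1(x)-\varphi_1(y)|\gtrsim\min\{d_Y(x,y)/D,\ 2^J\}.
\]
Indeed, if $d_Y(x,y)\le26D$, then the first summand gives this. Otherwise use the largest $j\le J$ with $13DS_j<d_Y(x,y)$.

Dividing $\varphi_1$ by $C\lambda\sqrt M$ gives a map $\varphi$ that is $1$-Lipschitz for $d$. By \eqref{eq:delta},
\[
|\varphi(x)-\varphi(y)|\gtrsim\frac1{\sqrt M}\min\Big\{\frac{d(x,y)}D,\ \frac{2^{MD}}{D^3}\,\delta\Big\}.
\]
A sufficiently large absolute constant $M$ gives the assertion for all $D\ge1$.
\end{proof}

\subsection{A local Kirszbraun lemma}

The converse construction first produces a map that behaves well at scale $\Delta$ but may jump across edges. The next lemma removes the jumps. It uses no partition of unity, so neither degrees nor dimensions enter.

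\begin{lemma}[Smoothing]\label{L:smooth}
Let $(V,d)$ be a countable metric space. Let $\Delta>0$, let $r_x>0$ for $x\in V$, and let $P_0,Q:V\to\ell_2$ satisfy
\begin{align*}
|P_0(x)-P_0(y)|&\le r_x&&\text{if }d(x,y)\le2\Delta,\\
|Q(x)-Q(y)|&\ge3\max\{r_x,r_y\}&&\text{if }\Delta<d(x,y)\le2\Delta.
\end{align*}
Then there is $P:V\to\ell_2$ such that $|P(x)-P_0(x)|\le r_x$ for all $x$, and $|P(x)-P(y)|\le|Q(x)-Q(y)|$ whenever $d(x,y)\le\Delta$.
\end{lemma}

\begin{proof}
Let $(e_x)$ be the standard basis of $\ell_2(V)$. Over each $x\in V$ place two points of $\ell_2\oplus\ell_2(V)$,
\[
x^\circ:=(Q(x),0),\qquad x^*:=(Q(x),r_xe_x).
\]
Give $x^*$ the value $P_0(x)$. We assign values $P(x)$ to the points $x^\circ$ one at a time, maintaining the following property.
\begin{itemize}
\item[($\ast$)] If two points with assigned values lie over $x,y$ with $d(x,y)\le\Delta$, then their values differ by at most their distance.
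\end{itemize}
This holds initially, since $|x^*-y^*|\ge r_x$ for $x\ne y$. Applied to $x^\circ$ and $x^*$, it gives $|P(x)-P_0(x)|\le r_x$.

Let $z^\circ$ be the next point. Consider all points with assigned values that lie over the ball of radius $\Delta$ about $z$. Two of them lie over some $x,y$ with $d(x,y)\le2\Delta$. If $d(x,y)\le\Delta$, then ($\ast$) applies. Otherwise their values differ by at most $2r_x+r_y\le|Q(x)-Q(y)|$, which is at most their distance. The assignment is therefore $1$-Lipschitz on these points, and (K) supplies a value at $z^\circ$ that preserves ($\ast$). When all values have been assigned, ($\ast$) gives both conclusions.
\end{proof}

\subsection{From Hilbert space to Lobachevsky space}

The construction follows the outline of \cite{BS}: one embeds a power of a visual metric by summing over scales as in \cite{Assouad}, and then forms a hyperbolic cone. The doubling hypothesis used there is replaced by $\varphi$, Minty's theorem, and Lemma~\ref{L:smooth}.

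\begin{proof}[Proof of Theorem~\ref{T:formula}]
By Proposition~\ref{P:necessity}, it remains to construct $g$ from a $1$-Lipschitz map $\varphi$ satisfying \eqref{eq:local}. The first estimate in \eqref{eq:main} then gives $\cL(G)\lesssim\Delta/\delta\lesssim D$. Write
\[
b(x):=d(o,x),\qquad(x|y):=(x|y)_o,\qquad h_x:=e^{-b(x)/\Delta},\qquad m(x,y):=(x|y)/\Delta.
\]
Then $h_x,h_y\le e^{-m(x,y)}$, and
\begin{equation}\label{eq:m}
e^{-m(x,y)}=\sqrt{h_xh_y}\;e^{d(x,y)/(2\Delta)}.
\end{equation}

\step1{One level.}
Put $q(x,y):=e^{-(x|y)/(2\delta)}$ for $x\ne y$, and $q(x,x):=0$. Since $e^{1/2}<2$, (F) gives a metric $\varrho$ on $V$ with $q/4\le\varrho\le q$.

Let $k\ge0$ be an integer for which $V_k:=\{b\ge k\}$ is nonempty. For $x\in V_k$, let $\pi(x)$ be the vertex at distance $k$ from $o$ on a fixed geodesic from $o$ to $x$. Then $(x|\pi(x))=k$. The triangle inequality gives the lower bound below, and two applications of hyperbolicity give the upper bound:
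\begin{equation}\label{eq:ancestors}
2(k-(x|y))\le d(\pi(x),\pi(y))\le2\max\{k-(x|y),0\}+4\delta\qquad(x,y\in V_k).
\end{equation}

Let $N\subseteq V_k$ be maximal subject to $(x|y)\le k$ for all distinct $x,y\in N$. For such a pair put $s:=k-(x|y)\ge0$. Then
\[
|\varphi(\pi(x))-\varphi(\pi(y))|\le2s+4\delta\le8\delta e^{s/(4\delta)}\le16\delta\,e^{k/(4\delta)}\varrho(x,y)^{1/2}.
\]
By (M), the restriction of $\varphi\circ\pi$ to $N$ extends to $f_k:V\to\ell_2$ with
\begin{equation}\label{eq:holder}
|f_k(x)-f_k(y)|\le16\delta\,e^{(k-(x|y))/(4\delta)}\qquad(x,y\in V).
\end{equation}
Each $x\in V_k\setminus N$ has some $x'\in N$ with $(x|x')>k$. By \eqref{eq:ancestors} and \eqref{eq:holder}, it follows that $|f_k(x)-\varphi(\pi(x))|\le20\delta$ on $V_k$.

Now let $x,y\in V_k$ satisfy $k-(x|y)\ge\Delta$. By \eqref{eq:ancestors} and \eqref{eq:local}, we have $|\varphi(\pi(x))-\varphi(\pi(y))|\ge50\delta$. Hence
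\begin{equation}\label{eq:far}
|f_k(x)-f_k(y)|\ge10\delta.
\end{equation}

\step2{All levels.}
Summing over the integers $i\ge0$ with $V_{i\Delta}\ne\varnothing$, define
\[
P_0(x):=\bigoplus_ie^{-i}\,\psi\big(f_{i\Delta}(x)/\delta\big).
\]
Fix $x,y$ and write $m=m(x,y)$. For $i>m$, the $i$-th components differ by at most $\sqrt2e^{-i}$. For $i\le m$, \eqref{eq:holder} and $\Delta\ge50\delta$ show that they differ by at most $23e^{-i}e^{12(i-m)}$. Hence, for an absolute constant $C_1$,
\begin{equation}\label{eq:P0upper}
|P_0(x)-P_0(y)|\le C_1e^{-m}.
\end{equation}
If $b(x),b(y)\ge(x|y)+2\Delta$, then \eqref{eq:far} applies to the level $k=i\Delta$ with $m+1\le i<m+2$. This gives
\begin{equation}\label{eq:P0lower}
|P_0(x)-P_0(y)|\ge e^{-2}e^{-m}.
\end{equation}

\step3{Smoothing.}
Put $\xi(x):=\psi(\varphi(x)/(50\delta))$. By \eqref{eq:local} and \eqref{eq:gauss},
\begin{equation}\label{eq:xi}
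\min\{d(x,y)/\Delta,1\}\le|\xi(x)-\xi(y)|\lesssim d(x,y)/\delta.
\end{equation}
Let $r_x:=C_1e^2h_x$ and $Q(x):=3C_1e^3h_x\xi(x)$. If $d(x,y)\le2\Delta$, then $\sqrt{h_xh_y}$ is within a factor $e$ of both $h_x$ and $h_y$. The first hypothesis of Lemma~\ref{L:smooth} therefore follows from \eqref{eq:m} and \eqref{eq:P0upper}, and the second from \eqref{eq:cone} and \eqref{eq:xi}. Let $P$ be the resulting map. On an edge $xy$ we have $|h_x-h_y|\lesssim\sqrt{h_xh_y}/\Delta$, so
\begin{equation}\label{eq:edge}
|P(x)-P(y)|\le|Q(x)-Q(y)|\lesssim\sqrt{h_xh_y}/\delta.
\end{equation}

Define $g_0(x):=(P(x),h_x)\in\Lob$. We claim that
\begin{equation}\label{eq:g0}
\dL(g_0(x),g_0(y))\ge d(x,y)/\Delta-C\qquad(x,y\in V).
\end{equation}
Fix $C_2\ge2$ with $4C_1e^{4-C_2}\le1$. If $b(x),b(y)\ge(x|y)+C_2\Delta$, then $r_x+r_y\le\frac12e^{-2-m}$. By \eqref{eq:P0lower}, $|P(x)-P(y)|\ge\frac12e^{-2-m}$, and \eqref{eq:g0} follows from \eqref{eq:dist} and \eqref{eq:m}. Otherwise
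\[
|b(x)-b(y)|=d(x,y)-2\big(\min\{b(x),b(y)\}-(x|y)\big)\ge d(x,y)-2C_2\Delta,
\]
and \eqref{eq:g0} holds because the logarithm of the height is $1$-Lipschitz.

\step4{The embedding.}
Set $g(x):=\big(h_x\xi(x)\oplus P(x),\,h_x\big)$, and write $s:=\dL(g(x),g(y))$. By \eqref{eq:dist} and \eqref{eq:cone},
\[
4\sinh^2\frac s2=|\xi(x)-\xi(y)|^2+\frac{|P(x)-P(y)|^2+2(h_x-h_y)^2}{h_xh_y}.
\]
On an edge, \eqref{eq:xi} and \eqref{eq:edge} give $s\lesssim1/\delta$. Hence $s\lesssim d(x,y)/\delta$ for every pair. The first term gives $s\gtrsim\min\{d(x,y)/\Delta,1\}$, and \eqref{eq:g0} gives $s\ge d(x,y)/\Delta-C$. Together these yield $s\gtrsim d(x,y)/\Delta$. Finally, $|P(x)-P(y)|$, $h_x$, and $h_y$ are all $O(e^{-m})$. So \eqref{eq:m} gives $\sinh(s/2)\lesssim e^{d(x,y)/(2\Delta)}$, and therefore $s\le d(x,y)/\Delta+C$. This proves \eqref{eq:main}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{C:infinite}]
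If $\cL(G)<\infty$, then $G$ is hyperbolic by Theorem~\ref{T:formula}. It embeds coarsely in $\ell_2$ because $(\Lob,\sqrt{\dL})$ embeds isometrically in Hilbert space \cite{FH}.

Conversely, let $\delta<\infty$ and let $\varphi_0$ be a $1$-Lipschitz coarse embedding. The map $\varphi(x):=\frac12(\varphi_0(x)\oplus e_x)$ is $1$-Lipschitz. It separates distinct vertices by at least $\frac12$, and all pairs beyond some distance $d_0\ge1$ by at least $50\delta$. So \eqref{eq:local} holds with $D=2d_0$, and Theorem~\ref{T:formula} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:algorithm}]
Let $G$ have $n$ vertices. Compute $\delta$ by examining all quadruples, and fix a root $o$. The map $x\mapsto e_x/\sqrt2$ shows that $\eu(G)\le n$. For $D=1,2,4,\ldots\le2n$, put $\Delta:=\lceil50\delta D\rceil$ and $h_x:=e^{-d(o,x)/\Delta}$. Look for a positive semidefinite matrix $(z_{xy})$ with vanishing $o$-th row such that, for all $x\ne y$,
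\[
4\sinh^2\frac{c\,d(x,y)}{2\Delta}\le\frac{z_{xx}+z_{yy}-2z_{xy}+(h_x-h_y)^2}{h_xh_y}\le4\sinh^2\frac{C\,d(x,y)}{2\delta}.
\]
Here $c$ is half the lower constant in the first estimate of \eqref{eq:main}, and $C$ is twice the upper constant. By \eqref{eq:dist}, the Gram vectors $p_x$ of a solution give an embedding $x\mapsto(p_x,h_x)$ of distortion $O(D)$.

If $D>\eu(G)$, then Theorem~\ref{T:formula} provides a solution with a factor $2$ to spare on each side. The heights and the bounds lie between $2^{-O(n)}$ and $2^{O(n)}$. The feasible set therefore contains a ball of radius $2^{-O(n)}$ and lies in a ball of radius $2^{O(n)}$. The ellipsoid method \cite{GLS}, run on data rounded to $O(n)$ bits, finds a solution in polynomial time, and its Gram vectors can be computed to the same order of precision. The first success occurs for some $D\le2\eu(G)\lesssim\cL(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:comparison}(2)]
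Let $D:=2\cL(G)$, and take $\varphi$ from Proposition~\ref{P:necessity}. Run the construction of Theorem~\ref{T:formula} with $D':=CD$ in place of $D$, so that $\Delta\asymp\delta D$. Put $g_1(x):=(P(x)/D',h_x)$. By \eqref{eq:edge}, the map $g_1$ has Lipschitz constant $O(1/\Delta)$. By \eqref{eq:dist} and \eqref{eq:g0},
\[
\dL(g_1(x),g_1(y))\ge d(x,y)/\Delta-2\log D'-C.
\]
This is at least $d(x,y)/(2\Delta)$ when $d(x,y)\ge C_3D^2\delta$, for an absolute constant $C_3$.

By part (1), there is a noncontracting map $F:g_1(V)\to\ell_2$ with Lipschitz constant $O(\sqrt{\log\log n})$. The map $D\varphi\oplus\Delta(F\circ g_1)$ has Lipschitz constant $O(D+\sqrt{\log\log n})$. Its second summand separates the pairs with $d\ge C_3D^2\delta$ by at least $d/2$. Its first summand separates the other pairs by at least $\min\{d/C,50D^2\delta\}\gtrsim d$.
\end{proof}

\section{Obstructions for general metrics}

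The proof of Theorem~\ref{T:hardness} has two ingredients. A binary tree forces any good embedding to have large scale, where (G) makes $\Lob$ behave like a tree. At that scale we encode graph colouring by long zigzag paths, each of which can be folded in several ways.

\subsection{Folding zigzag paths}

\begin{lemma}\label{L:fold}
Let $H$ be a finite simple graph with $m$ vertices and edges in total, and let $K\ge1$ be an integer. In time polynomial in $m$ and $K$ one can construct a rational metric space $Z$ with $O(mK^3)$ points and all nonzero distances at least $1$, such that:
\begin{enumerate}
\item if $H$ is $3$-colourable, then $c_T(Z)\le11K$;
\item otherwise, $c_T(Z)\ge K^2/30$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{letters} are the symbols $v_i$, where $v\in V(H)$ and $i\in\{1,2,3\}$. Let $W$ be the real vector space with one \emph{level} coordinate, one \emph{sign} coordinate, and one coordinate for each letter, equipped with the maximum norm $\|\cdot\|$.

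\step1{The construction.}
A \emph{label} is a vector $\iota=(\sigma(K-j),je_a)$ in the sign and letter coordinates, where $\sigma=\pm1$, $a$ is a letter, and $0\le j\le K$ is an integer. Its \emph{meridian} is the $1$-Lipschitz curve
\[
s\mapsto(s,w(s)\iota)\in W,\qquad0\le s\le2K,\qquad w(s):=\min\{s,2K-s\}/K.
\]
Every meridian joins the south pole $(0,0)$ to the north pole $(2K,0)$.

The \emph{block} of a letter $a$, with sign $\sigma$, is the sequence of $2K+2$ labels with $j=0,1,\dots,K,K,\dots,1,0$. In a concatenation of blocks of one sign, consecutive labels differ by at most $1$. The \emph{peak} label $(0,Ke_a)$ occurs twice in succession, hence at both an odd and an even position.

Form a metric graph $\Gamma$ from a point $O$, the vertices of $H$, and the following internally disjoint paths. Each path consists of one arc of length $2K^2$ for each label in its sequence.
\begin{itemize}
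\item For each vertex $v$ and each sign, there is a path from $O$ to $v$. Its sequence consists of the blocks of $v_1,v_2,v_3$, followed by a repetition of the last label.
\item For each edge $uv$, oriented once and for all, and each colour $i$, there is a path from $u$ to $v$ with sign $+$. If $i',i''$ are the other colours, its blocks are those of
\[
u_{i'},\ u_{i''},\ v_i,\ u_i,\ v_{i'},\ v_{i''}.
\]
\end{itemize}
Define $\Theta:\Gamma\to W$ by sending $O$ to the south pole and each $v$ to the north pole. The successive arcs of a path are sent onto their meridians in alternating directions, with the level changing at rate $1/K$. This is consistent, because paths of the first kind have an odd number of arcs and those of the second kind have an even number. The map $\Theta$ is $(1/K)$-Lipschitz.

Let $Z$ consist of the points at integer distance from the ends of the arcs, with the metric
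\[
d(x,y):=K\|\Theta(x)-\Theta(y)\|+\min\{K,d_\Gamma(x,y)\}.
\]

\step2{A colouring gives a tree.}
Let $\chi$ be a proper colouring. Start with a star that has centre $O$ and, for each $v$, a leg of length $2K$ ending at $v$. Give this leg the peak label of $v_{\chi(v)}$.

On a path from $O$ to $v$, select an arc in odd position that carries this label. On a path from $u$ to $v$, the block of $u_{\chi(u)}$ precedes that of $v_{\chi(v)}$, because $\chi(u)\ne\chi(v)$. Select a peak arc of the former in odd position and a peak arc of the latter in even position. Map the selected arcs linearly onto the corresponding legs. The remaining arcs form stretches of even length, and we split each stretch into consecutive pairs. Map each pair out and back along a new pendant segment of length $2K$. Attach this segment at the point of the star where the stretch occurs, and give it the label of the first arc of the pair.

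We obtain a tree $T$ of diameter at most $8K$ and a $(1/K)$-Lipschitz map $f:\Gamma\to T$. Sending each segment of $T$ to the meridian of its label defines a $1$-Lipschitz map $\Theta_T:T\to W$ with $\|\Theta-\Theta_T\circ f\|\le1$. For distinct $x,y\in Z$ put $\tau(x,y):=d_T(f(x),f(y))+3$. This is a tree metric, obtained by adding pendant edges of length $3/2$. We have
\[
d\le K(d_T+2)+K=K\tau,\qquad\tau\le3+\min\{8K,d_\Gamma/K\}\le11d.
\]
Thus $c_T(Z)\le11K$.

\step3{A tree gives a colouring.}
Suppose that $f:Z\to T$ is a map to a tree with $d/D\le d_T\le d$ and $D\le K^2/30$. Neighbouring points of $Z$ have $d\le2$. Extend $f$ continuously to $\Gamma$ along geodesics of $T$. If $f(x)=f(y)$, then nearest points $\bar x,\bar y\in Z$ have images at distance at most $2$, so $d(\bar x,\bar y)\le2D$. Therefore
\begin{equation}\label{eq:fibre}
f(x)=f(y)\quad\Longrightarrow\quad\|\Theta(x)-\Theta(y)\|\le(2D+1)/K\le K/10.
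\end{equation}

Fix $v$, and let $I_v$ be the geodesic from $f(O)$ to $f(v)$. The image of every path from $O$ to $v$ contains $I_v$. The images of $\{\text{level}\le K\}$ and $\{\text{level}\ge K\}$ are closed, cover $I_v$, and contain $f(O)$ and $f(v)$ respectively. So they share a point $t_v\in I_v$. By \eqref{eq:fibre}, we have $w\ge9/10$ throughout the fibre $f^{-1}(t_v)$.

This fibre contains a point $x$ of the positive path from $O$ to $v$, and also a point of the negative one. Their sign coordinates are nonnegative and nonpositive, respectively. So the label at $x$ satisfies $w(K-j)\le K/10$, whence $wj\ge8K/10$. Let $v_i$ be the letter of this label, and put $\chi(v):=i$. By \eqref{eq:fibre}, every point of $f^{-1}(t_v)$ has positive $v_{\chi(v)}$-coordinate. It therefore lies in a block of that letter.

Now let $uv$ be an edge. The paths from $O$ to $v$ contain no letter of $u$, so $t_u\notin I_v$. Likewise $t_v\notin I_u$. In the tripod spanned by $f(O),f(u),f(v)$, the points $t_u$ and $t_v$ thus lie off the centre, on the legs of $f(u)$ and $f(v)$ respectively. Every path from $f(u)$ to $f(v)$ meets $t_u$ before it meets $t_v$. Hence the block of $u_{\chi(u)}$ precedes the block of $v_{\chi(v)}$ on all three paths from $u$ to $v$. On the path of colour $i$, however, $v_i$ precedes $u_i$. It follows that $\chi(u)\ne\chi(v)$, so $\chi$ is a proper colouring.
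\end{proof}

\subsection{Forcing the scale}

\begin{proof}[Proof of Theorem~\ref{T:hardness}]
We reduce from $3$-colourability. Let $H$ have size $m$, which we may assume large. Let $B$ be a complete binary tree with $N\asymp m^2$ vertices, put $K:=\lceil(\log\log N)^{1/4}\rceil$, and take $Z$ from Lemma~\ref{L:fold}. Then $|Z|\le N$. Multiply the metric of $Z$ by $N^2$, and glue $Z$ to $B$ at one point. The resulting space $X$ has $n\in[N,2N]$ points.

If $H$ is $3$-colourable, then gluing the two trees gives $\cL(X)\le c_T(X)\le11K$.

Suppose that $H$ is not $3$-colourable, and let $f:X\to\Lob$ satisfy $\lambda d/D\le\dL\le\lambda d$. If $\lambda\diam B\le1$, then $F_*\circ f$ embeds $B$ in $\ell_2$ with distortion $O(D)$. By (T), we get $D\gtrsim\sqrt{\log\log N}\gtrsim K^2$.

Otherwise $\lambda>1/N$, and distinct points of $f(Z)$ are at least $N/D$ apart. If $D\le K^2$, this distance exceeds $2C_0\log N$. Then (G) gives $c_T(Z)\le2D$, and so $D\ge K^2/60$.

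In every case $\cL(X)\gtrsim K^2$. The ratio between the two outcomes is at least $cK\ge c'(\log\log n)^{1/4}$.
\end{proof}

\section{Examples and ramifications}

\subsection{A cycle attached to a tree}
Let $G$ consist of a long cycle of length $N$ and a finite complete binary tree of depth at least $N$, glued at one vertex. Each piece has $\cL=O(1)$. Nevertheless
\[
\cL(G)\asymp\sqrt{\log N},
\]
whatever the depth of the tree.

To see this, note that $\delta(G)\asymp N$. A map satisfying \eqref{eq:local} embeds a binary tree of depth $cN$ with distortion at most $D$, so $D\gtrsim\sqrt{\log N}$ by (T). For the upper bound, place the tree in $\Lob$ with $\dL\asymp d$. Apply $F_*$ and the maps \eqref{eq:threshold} with $2^j\le N^2$, and place the cycle on a round circle in an orthogonal plane. After normalization, this is a $1$-Lipschitz map that separates each pair by at least $c\min\{d,N^2\}/\sqrt{\log N}$. Hence $\eu(G)\lesssim\sqrt{\log N}$.

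\subsection{Hyperbolicity alone is not enough}
The combinatorial horoball over any graph is Gromov hyperbolic with an absolute constant, and its base is coarsely embedded in it \cite{GM}. If the base contains a sequence of expanders isometrically, then the horoball does not embed coarsely in $\ell_2$. By Corollary~\ref{C:infinite}, it has no bi-Lipschitz embedding in Lobachevsky space of any dimension.

\subsection{Open questions}

\begin{quest}[The exponent for general metrics]
Theorems~\ref{T:comparison} and~\ref{T:hardness} place the approximability of $\cL$ between $(\log\log n)^{1/4}$ and $(\log\log n)^{1/2}$. What is the correct exponent? Does Theorem~\ref{T:comparison}(2) hold for all finite metric spaces?
\end{quest}

\begin{quest}[Prescribed dimension]
Does Theorem~\ref{T:formula} have an analogue for Lobachevsky space of a fixed dimension, with a Euclidean space of comparable dimension in place of $\ell_2$?
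\end{quest}

\end{document}
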